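\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{setting}[thm]{Setting}
\newtheorem{construction}[thm]{Construction}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\W}{\mathbb{W}}
\newcommand{\ii}{\mathbf{i}}
\newcommand{\bb}{\boldsymbol{b}}
\newcommand{\bX}{\mathcal{X}}
\newcommand{\cX}{\check{\mathcal{X}}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cOm}{\check{\Omega}}
\newcommand{\unu}{\underline{\nu}}
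\newcommand{\Bx}{\mathrm{Box}}
\newcommand{\Vol}{\mathrm{Vol}}
\newcommand{\age}{\mathrm{age}}
\newcommand{\ev}{\mathrm{ev}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Integral cycles and SYZ for toric CY orbifolds]{Integral cycles, SYZ mirror symmetry,\\ and central charges\\ for toric Calabi-Yau orbifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\bX$ be a semi-projective toric Calabi-Yau (CY) orbifold of any dimension $n$, and let $\cX$ be its Strominger-Yau-Zaslow (SYZ) mirror, whose coefficients count holomorphic orbi-disks. We construct an isomorphism from the compactly supported $K$-group of $\bX$ onto $H_n(\cX;\Z)$ which takes central charges to periods and the Euler form to the intersection form. This proves Hosono's conjecture for toric CY orbifolds in every dimension. The isomorphism is then used to
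\begin{itemize}
\item[(1)] prove the open mirror theorem of Chan-Cho-Lau-Tseng with integral cycles for all K\"ahler parameters, and find the exact cyclotomic field of coefficients needed for each orbifold parameter, and
\item[(2)] identify parallel transport of integral cycles across any wall of the secondary fan with the window isomorphism of $K$-groups.
\end{itemize}
\end{abstract}

\maketitle

\section{Introduction}

\subsection{SYZ mirrors and their periods}
Let $\bX$ be a semi-projective toric Calabi-Yau (CY) orbifold of dimension $n\geq 2$. Chan, Cho, Lau and Tseng \cite{CCLT}, extending the work of Chan-Lau-Leung \cite{CLL} on manifolds, obtained from the Gross fibration of $\bX$ the {\em SYZ mirror}
$$\cX=\{(u,v,z)\in\C^2\times(\C^\times)^{n-1}\mid uv=g(z)\},\qquad \cOm=\frac{dz_1}{z_1}\wedge\cdots\wedge\frac{dz_{n-1}}{z_{n-1}}\wedge\frac{du}{u},$$
where
\begin{equation}\label{eq:SYZ}
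g(z)=\sum_{i=0}^{m-1}e^{t_i}(1+\delta_i)z^{\bb_i}+\sum_{\age(\nu)=1}e^{\sum_ic_{\nu i}t_i}(\tau_\nu+\delta_\nu)z^\nu .
\end{equation}
Here $\bb_i$ generates the $i$-th ray of the fan, $-t_i$ is the complexified area of the corresponding basic disk, and $\tau_\nu$ is the parameter of the twisted sector $\nu=\sum_ic_{\nu i}\bb_i$. The series $1+\delta_i$ and $\tau_\nu+\delta_\nu$ are generating functions of genus 0 open orbifold Gromov-Witten (GW) invariants. A curve class $d$ has K\"ahler parameter $q^d=e^{\sum_it_id_i}$.

The main result of \cite{CCLT} is the {\em open mirror theorem}: the parameters $\log q^d$ and $\tau_\nu$ are periods of $\cOm$. The cycles in that theorem have complex coefficients. The conjecture behind it, which goes back to Gross-Siebert \cite{GS} and was formulated for manifolds in \cite[Conjecture 1.1]{CLL} and \cite[Conjecture 2]{CLT}, asks for cycles which are part of a basis of $H_n(\cX;\Z)$. A conjecture of Hosono \cite[Conjectures 2.2 and 6.3]{Hosono} goes further. It predicts the whole lattice $H_n(\cX;\Z)$, together with its periods and its intersection form, in terms of coherent sheaves on $\bX$.

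\subsection{Integral cycles}
Let $K_c(\bX)$ be the Grothendieck group of coherent sheaves supported on the union of the compact toric strata, and let $\chi$ be the Euler form. Let $Z_{t,\tau}(E)$ be the central charge of $E\in K_c(\bX)$, built from the Gamma class and the genus 0 closed GW invariants of $\bX$ (Definition \ref{defn:Z}). We write $\ii=\sqrt{-1}$.

\begin{thm}[Integral open mirror theorem]\label{thm:main}
Let $\bX$ be a toric CY orbifold as in Setting \ref{setting}. For $(t,\tau)$ near the large volume limit there is a flat family of isomorphisms
$$\gamma:K_c(\bX)\xrightarrow{\ \sim\ }H_n(\cX;\Z)$$
with the following properties.
\begin{enumerate}
\item $\displaystyle\int_{\gamma(E)}\cOm=(2\pi\ii)^n\,Z_{t,\tau}(E)$.
\item $\gamma(F)\cdot\gamma(E)=(-1)^{n(n-1)/2}\chi(F,E)$.
\item When the coefficient of $z^{\bb_i}$ in $g$ turns once counterclockwise around $0$, the class $\gamma(E)$ is transported to $\gamma(E\otimes\cO(-D_i))$.
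\end{enumerate}
\end{thm}

The closest earlier result is due to Fang, Liu, Yu and Zong \cite{FLYZ}. For $n=3$ they constructed an isomorphism satisfying (1), by reducing to the mirror curve. Iritani \cite{Iritani23} computed compact periods for canonical bundles, and Wang \cite{Wang} treated sheaves on curves. In arbitrary dimension, Han \cite{Han} proved a dual statement about line bundles and noncompact cycles in the complement of $\{g=0\}$. Yamamoto \cite{Yamamoto} attached cycles in $\{g=0\}$ to sheaves on compact toric divisors when the triangulation is unimodular, and found their intersection numbers and the leading asymptotics of their periods. To our knowledge, neither the isomorphism nor the identity (1) for all compact classes was known in general for $n\geq4$.

Our proof starts from sections of the logarithm map which are mirror to line bundles, as in \cite{Abouzaid,Hanlon,Iritani09,Fang}. Alternating sums of such cycles also appear in \cite{Yamamoto}. We choose the sections so that the noncompact ends of a Koszul complex cancel exactly. Periods and intersection numbers then become linear maps on equivariant $K$-theory, so they can be computed at the torus fixed points. The idea of checking central charges equivariantly, one fixed point at a time, is taken from \cite{FLYZ}. At a fixed point our cycle is a product of Hankel contours, like those used by Matsubara-Heo \cite{MH} for generic exponents. Finally, we deduce that $\gamma$ is onto from the unimodularity of the Euler pairing.

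\subsection{Applications}
\subsubsection{Open mirror theorems}
The first application decides which of the cycles in \cite[Theorem 1.6]{CCLT} can be made integral. The {\em order} $o(\nu)$ of a twisted sector is the least common denominator of the numbers $c_{\nu i}$.

\begin{thm}[See Section \ref{sec:open}]\label{thm:open}
Let $\bX$ be as in Setting \ref{setting}.
\begin{enumerate}
\item Let $d^{(1)},\ldots,d^{(r)}$ be a basis of $\{d\in\Z^m\mid\sum_id_i\bb_i=0\}$, which is $H_2(\bX;\Z)$ if $\bX$ is a manifold. There are flat classes $\gamma_0,\ldots,\gamma_r$, forming part of a basis of $H_n(\cX;\Z)$, such that
$$\int_{\gamma_0}\cOm=(2\pi\ii)^n,\qquad q^{d^{(s)}}=\exp\Big(-\frac{1}{(2\pi\ii)^{n-1}}\int_{\gamma_s}\cOm\Big)\quad(1\leq s\leq r).$$
\item Let $\nu$ be a twisted sector of age one and put $\varpi=e^{2\pi\ii/o(\nu)}$. There is a flat class $\gamma_\nu\in H_n(\cX;\Z[\varpi])$ such that
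$$\int_{\gamma_\nu}\cOm=\frac{(2\pi\ii)^n}{\prod_i\Gamma(1-c_{\nu i})}\,\tau_\nu .$$
Conversely, if a nonzero constant multiple of $\tau_\nu$ is the period of a flat class with coefficients in a field $\Bbbk\subset\C$, then $\varpi\in\Bbbk$.
\end{enumerate}
\end{thm}

Part (1) is the conjecture of \cite{CLL,CLT}, with $\cOm$ normalized by $(2\pi\ii)^{1-n}$, and it extends that conjecture to orbifolds. For manifolds, integral cycles with logarithmic periods were constructed earlier: for surfaces in \cite{LLW}, for local del Pezzo surfaces in \cite{DK}, and from tropical curves in \cite{RS,Wang}. Part (2) shows that the integral form of \cite[Theorem 1.6]{CCLT} is {\em false} as soon as an age-one sector has order at least $3$, however $\cOm$ is scaled.

\subsubsection{Crepant transformations}
Two toric CY orbifolds with the same polytope are joined by a chain of wall-crossings in the secondary fan. The second application describes each step, whether it is a partial resolution or a flop.

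\begin{thm}[See Theorem \ref{thm:wall}]
Let $\bX_+$ and $\bX_-$ be separated by one wall. There is a path between their large volume limits along which parallel transport on $H_n(\cX;\Z)$ corresponds, under $\gamma$, to the window isomorphism of $K$-groups. Along this path the SYZ mirror of $\bX_+$ continues to that of $\bX_-$, and the flat coordinates of $\bX_-$ are explicit linear combinations of central charges of $\bX_+$.
\end{thm}

The analytic continuation of the hypergeometric series is known from Borisov-Horja \cite{BH06} and Coates-Iritani-Jiang \cite{CIJ}. What we add is the statement about integral homology, which \cite{FLYZ} propose for $n=3$ as future work.

\begin{remark}
Our results concern $K$-groups and homology classes. We do not show that the cycles are Lagrangian, and we prove no equivalence of categories. GW theory enters only through the two published results recalled in Section \ref{sec:mirror}.
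\end{remark}

\subsection{Organization}
Section \ref{sec:prelim} collects the facts we need on $K$-theory and hypergeometric series. The cycles are constructed in Section \ref{sec:cycles}, and their intersection numbers and periods are computed in Section \ref{sec:computation}. Theorems \ref{thm:main} and \ref{thm:open} are proved in Section \ref{sec:theorems}. Section \ref{sec:wall} treats crepant transformations.

\section{Preliminaries on toric orbifolds}\label{sec:prelim}

In this section we fix notation and recall the two mirror theorems that we use. We refer to \cite{BCS} for toric orbifolds.

\subsection{Toric CY orbifolds}
\begin{setting}\label{setting}
Let $N=\Z^{n-1}\oplus\Z$ with $n\geq2$, let $M$ be the dual lattice, and let $\unu\in M$ be the last coordinate. Let $\cP\subset\{\unu=1\}$ be a lattice polytope of dimension $n-1$, with lattice points $\bb_0,\ldots,\bb_{m'-1}$. Let $\Sigma$ be the fan over a regular triangulation of $\cP$ with vertices $\bb_0,\ldots,\bb_{m-1}$. We write $\bX$ for the associated toric orbifold, $\T$ for its torus and $D_i$ for its toric divisors.
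\end{setting}

Until Section \ref{sec:wall}, the indices $i,j$ run over the rays and $a$ runs over all lattice points of $\cP$. A cone is identified with its set of indices $I$, and $V(I)$ is its orbit closure. This is compact exactly when $I$ is {\em interior}, that is, not contained in $\partial|\Sigma|$. The union of the compact $V(I)$ is the {\em core}. The letter $\sigma$ always denotes a maximal cone, so $V(\sigma)=BG_\sigma$ is a fixed point. For $\lambda\in N_\C$ we write $\lambda=\sum_{i\in\sigma}\lambda^\sigma_i\bb_i$, and we put $\lambda_a^\sigma=0$ for $a\notin\sigma$.

The set $\Bx(\sigma)$ consists of the points $\nu=\sum_{i\in\sigma}c_{\nu i}\bb_i$ of $N$ with $0\leq c_{\nu i}<1$. It has $|G_\sigma|$ elements, and $\sum_\sigma|G_\sigma|$ is the normalized volume $\Vol(\cP)$. We put $c_{\nu i}=0$ for $i\notin\sigma$. The union $\Bx$ of these sets indexes the components $\bX_\nu$ of the inertia stack, and $\age(\nu)=\sum_ic_{\nu i}\in\Z$. The elements of age one are $\bb_m,\ldots,\bb_{m'-1}$, and we also use $\nu$ as an index for them.

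\subsection{$K$-groups}
Let $K(\bX)$ be the Grothendieck group of $\bX$, and let $K^\T(\bX)$ and $K_c^\T(\bX)$ be the equivariant groups. Put $L_i=[\cO(D_i)]$ and $L^k=\prod_iL_i^{k_i}$ for $k\in\Z^m$. The ring $K^\T(\mathrm{pt})=\Z[M]$ acts through $e^p=\prod_iL_i^{\langle\bb_i,p\rangle}$ for $p\in M$. The structure sheaf of $V(I)$ has class $\cO_I=\prod_{i\in I}(1-L_i^{-1})$, and this product is zero if $I$ is not a cone.

The restriction of a class $E$ to the orbit of $I$ is a Laurent polynomial $E|_I\in\Z[L_i^{\pm1}:i\in I]$, obtained by setting $L_j=1$ for $j\notin I$. If $E\in K_c^\T(\bX)$, then $E|_I=0$ unless $I$ is interior. We write $\chi(F,E)=\chi(F^\vee\otimes E)$, extend it bilinearly over $\C$, and denote its equivariant version by $\chi^\T$.

The next proposition is standard; compare \cite{BH15}. We include the proof because we need it over $\Z$.

\begin{prop}\label{prop:K}
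\hfill
\begin{enumerate}
\item[(a)] The $L^k$ span $K^\T(\bX)$ and $K(\bX)$, and $K_c^\T(\bX)\to K_c(\bX)$ is onto.
\item[(b)] The groups $K(\bX)$ and $K_c(\bX)$ are free of rank $\Vol(\cP)$, and the pairing $\chi:K(\bX)\times K_c(\bX)\to\Z$ is perfect.
\item[(c)] For each $E\in K_c^\T(\bX)$ there is a nonzero $r\in\Z[M]$ such that $rE$ is an integral combination of the classes $L^k\cO_\sigma$.
\end{enumerate}
\end{prop}

\begin{proof}
Take a generic $\lambda\in N$ in the interior of $|\Sigma|$, and put $\sigma^\pm=\{i\in\sigma\mid\pm\lambda_i^\sigma>0\}$. The attracting and repelling cells of $V(\sigma)$ for the cocharacter $\lambda$ are vector bundles over $BG_\sigma$, with closures $V(\sigma^-)$ and $V(\sigma^+)$. The attracting cells partition $\bX$, and the repelling cells partition the core. Using the moment map of $\lambda$, order the fixed points so that $V(\sigma)$ is the first fixed point of $V(\sigma^-)$ and the last one of $V(\sigma^+)$.

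For each $\sigma$ choose line bundles $L^k$ which restrict to the $|G_\sigma|$ characters of $G_\sigma$. By the localization sequence and homotopy invariance, the classes $L^k\cO_{\sigma^-}$ generate $K(\bX)$ and the classes $L^k\cO_{\sigma^+}$ generate $K_c(\bX)$. The same classes generate the equivariant groups over $\Z[M]$. This gives (a).

If $V(\sigma^-)$ meets $V(\sigma'^+)$, the intersection is compact and contains a fixed point, so $\sigma\leq\sigma'$. For $\sigma=\sigma'$ the two meet transversally in $V(\sigma)$. Hence the matrix of $\chi(F\otimes E)$ on our generators is block triangular, with permutation matrices on the diagonal. This gives (b).

The restrictions of the $L^k\cO_{\sigma^+}$ to the fixed points are also block triangular, and each diagonal block is multiplication by a nonzero Laurent polynomial. So a class in $K_c^\T(\bX)$ is determined by its restrictions to the fixed points. Now $\prod_{i\in\sigma}(1-L_i^{-|G_\sigma|})$ is divisible by $\cO_\sigma$ and is the restriction of a nonzero $r_\sigma\in\Z[M]$. With $r=\prod_\sigma r_\sigma$ we can therefore write $(rE)|_\sigma=f_\sigma\cO_\sigma$ for Laurent polynomials $f_\sigma$. Then $rE=\sum_\sigma f_\sigma\cO_\sigma$, which gives (c).
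\end{proof}

We regard $e^p$ as the function $e^{2\pi\ii\langle\lambda,p\rangle}$ of $\lambda\in N_\C$. For $E\in K_c^\T(\bX)$ and $\nu\in\Bx(\sigma)$, define the meromorphic function
$$E_{\sigma,\nu}(\lambda)=\frac1{|G_\sigma|}\,\frac{E|_\sigma}{\cO_\sigma}\bigg|_{L_i=e^{2\pi\ii(c_{\nu i}+\lambda_i^\sigma)}}.$$
It is $\Z[M]$-linear in $E$. Orthogonality of characters gives the Lefschetz formula
\begin{equation}\label{eq:Lef}
\chi^\T(E)=\sum_\sigma\sum_{\nu\in\Bx(\sigma)}E_{\sigma,\nu}(\lambda)
\end{equation}
for $E=L^k\cO_\sigma$, and Proposition \ref{prop:K}(c) extends it to all $E$.

The ring $K(\bX)_\C$ is a finite-dimensional quotient of $\C[L_i^{\pm1}]$. The relations $e^p=1$, and $\cO_I=0$ for non-cones $I$, show that its spectrum consists of the points $L_i=e^{-2\pi\ii c_{\nu i}}$ with $\nu\in\Bx$. We write $K(\bX)_\C=\bigoplus_\nu K_\nu$ for the decomposition into local rings, and $\ev_\nu$ for evaluation at the $\nu$-th point. Thus $\ev_0$ is the rank.

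\subsection{Hypergeometric series and mirror theorems}\label{sec:mirror}
Consider the Laurent polynomials $g=\sum_aC_az^{\bb_a}$, where $z^{\bb_a}$ uses the first $n-1$ coordinates of $\bb_a$. We write $C_i=e^{\ell_i}$ and treat the logarithms $\ell_i$ as part of the data. The coefficients $C_\nu$ are allowed to vanish.

A {\em relation} is a vector $d\in\Q^{m'}$ with $\sum_ad_a\bb_a=0$; this forces $\sum_ad_a=0$. For $a\notin\sigma$, let $d^{\sigma,a}$ be the relation supported on $\sigma\cup\{a\}$ whose $a$-th entry is $1$. Put
$$y_{\sigma,a}=C^{d^{\sigma,a}},\qquad U_\epsilon=\{C\mid |y_{\sigma,a}|<\epsilon\text{ for all $\sigma$ and }a\notin\sigma\}.$$
The set $U_\epsilon$ is contractible, and it is nonempty because the triangulation is regular.

Let $\K_\sigma$ be the set of relations with $d_a\in\Z_{\geq0}$ for all $a\notin\sigma$, and put $\K=\bigcup_\sigma\K_\sigma$. For $d\in\K_\sigma$, the point $\nu(d)=\sum_i\{-d_i\}\bb_i$ lies in $\Bx(\sigma)$. For $x\in\C^m$, with $x_a=0$ for $a\geq m$, define
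$$\Phi_\nu(x)=\sum_{d\in\K,\ \nu(d)=\nu}\ \prod_a\frac{C_a^{d_a+x_a}}{\Gamma(1+d_a+x_a)}.$$
Since $\sum_ad_a=0$, Stirling's formula bounds the Gamma factors by an exponential in $|d|$. So the series converges normally for $C\in U_\epsilon$ and $x$ near $0$, once $\epsilon$ is small.

The {\em toric mirror map} is
\begin{equation}\label{eq:mirrormap}
t_i=\ell_i+A_i(C),\qquad \tau_\nu=\Phi_\nu(0)\prod_i\Gamma(1-c_{\nu i})\quad(\age(\nu)=1),
\end{equation}
where
$$A_i(C)=\sum_dC^d\,\frac{(-1)^{-d_i-1}(-d_i-1)!}{\prod_{a\neq i}d_a!},$$
summed over the integral $d\in\K$ whose only negative entry is $d_i$.

\begin{thm}[{\cite[Theorems 1.4 and 1.5]{CCLT}}]\label{thm:disk}
Near the large volume limit, the coefficients in \eqref{eq:SYZ} converge. The map $(t,\tau)\mapsto C$ which they define, with $\ell_i=t_i+\log(1+\delta_i)$, takes values in $U_\epsilon$ and is inverse to \eqref{eq:mirrormap}.
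\end{thm}

In \cite{CCLT} this is written as $1+\delta_i=e^{-A_i}$ and $\tau_\nu+\delta_\nu=C_\nu e^{-\sum_ic_{\nu i}(\ell_i+A_i)}$.

\begin{remark}
The theorem is stated in \cite{CCLT} for every $\bX$ as in Setting \ref{setting}, but the proof uses that $\cP\cap N$ generates $N$. This holds for manifolds and for $n\leq3$, and it fails for $[\C^4/\{\pm1\}]$. The general case reduces to it as follows. The sublattice $N'$ generated by $\cP\cap N$ defines a finite \'etale cover $\bX'\to\bX$ with the same age-one sectors. The orbifold fundamental group of a stable orbi-disk is generated by loops around its marked points. If these points have age one, the loops map to $0$ in $N/N'$. The disk therefore lifts to $\bX'$, uniquely once its boundary marked point is lifted, and it has the same deformations and obstructions there. So $\bX$ and $\bX'$ have the same generating functions, and they also have the same map \eqref{eq:mirrormap}.
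\end{remark}

Let $J_\nu(t,\tau;\hbar)\in H^*(\bX_\nu)$ be the components of the $J$-function of $\bX$ at the point $\sum_it_iD_i+\sum_\nu\tau_\nu\mathbf 1_\nu$. The mirror theorem for toric stacks, in the non-equivariant limit and written with Gamma functions, reads as follows.

\begin{thm}[\cite{CCIT}]\label{thm:closed}
Under the map \eqref{eq:mirrormap},
$$J_\nu(t,\tau;\hbar)=\hbar^{-\age(\nu)}\,\Phi_\nu(D/\hbar)\prod_i\Gamma(1-c_{\nu i}+D_i/\hbar).$$
\end{thm}

\begin{defn}[cf. \cite{Iritani09}]\label{defn:Z}
The {\em central charge} of $E\in K_c(\bX)$ is
$$Z_{t,\tau}(E)=\frac1{(2\pi\ii)^n}\sum_{\nu\in\Bx}\int_{\bX_\nu}J_\nu(t,\tau;-1)\,\mathrm{Ch}_\nu(E)\prod_{c_{\nu i}>0}\Gamma(c_{\nu i}+D_i)\prod_{c_{\nu i}=0}\Gamma(1+D_i).$$
Here $\mathrm{Ch}_\nu(E)\in H_c^*(\bX_\nu)$ is the orbifold Chern character, scaled so that $\mathrm{Ch}_\nu(L_i)=e^{2\pi\ii(c_{\nu i}+D_i)}$.
\end{defn}

Following \cite{BH06}, we also assemble the series into one $K$-class. Let $\cH\in K(\bX)_\C$ be the element whose component in $K_\nu$ is the germ $\Phi_\nu(x)$, where $L_i=e^{2\pi\ii(x_i-c_{\nu i})}$. Expanding the Gamma functions gives
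$$\Phi_0(x)=1+\sum_i(\ell_i+A_i-\Gamma'(1))x_i+O(|x|^2).$$
Since $\sum_iD_i=0$, it follows that
\begin{equation}\label{eq:H}
\ev_0(\cH)=1,\qquad c_1(\cH)=\frac1{2\pi\ii}\sum_it_iD_i,\qquad \ev_\nu(\cH)=\frac{\tau_\nu}{\prod_i\Gamma(1-c_{\nu i})}\quad(\age(\nu)=1).
\end{equation}
The substitution $\ell_i\mapsto\ell_i+2\pi\ii$ multiplies $\cH$ by $L_i$.

\section{Construction of the cycles}\label{sec:cycles}

In this section we attach a class in $H_n(\cX;\Z)$ to each element of $K_c^\T(\bX)$. Here $\cX=\{uv=g\}$ for an arbitrary $C\in U_\epsilon$.

\subsection{Dominant monomials}
Write $\xi=\rho+\ii\theta\in M_\C$, with coordinates $(\log z_1,\ldots,\log z_{n-1},\log z_0)$. Let $d\xi$ be the wedge product of their differentials, and orient $M_\R$ by it. Put
$$w_a=C_ae^{\langle\bb_a,\xi\rangle},\qquad W=\sum_aw_a=z_0\,g(z),\qquad \mu=1+\sum_a|w_a|,\qquad\mu_\sigma=1+\sum_{i\in\sigma}|w_i|.$$
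Setting $u=W$ and $v=1/z_0$ identifies $M_\C/2\pi\ii M$ with $\{v\neq0\}\subset\cX$, and $d\xi$ with $\cOm$.

The functions $\zeta_i=\ell_i+\langle\bb_i,\xi\rangle$ for $i\in\sigma$ are coordinates on $M_\C$, and
\begin{equation}\label{eq:wa}
w_a=y_{\sigma,a}\exp\Big(\sum_{i\in\sigma}(\bb_a)^\sigma_i\zeta_i\Big),\qquad\sum_{i\in\sigma}(\bb_a)_i^\sigma=1,
\end{equation}
where $y_{\sigma,a}=1$ for $a\in\sigma$. Fix a small $\eta\leq1/(8m')$, and then take $\epsilon$ small in terms of $\eta$. Define
\begin{gather*}
S(\rho)=\{a\mid|w_a|\geq\eta\mu\},\qquad S'(\rho)=\{a\mid|w_a|\geq2\eta\mu\},\\
B_\sigma=\{\rho\mid|w_i|\geq\eta\mu_\sigma\text{ for all }i\in\sigma\}.
\end{gather*}
We call a subset of $M_\R$ {\em thin} if $\rho-(\log\mu)\unu$ is bounded on it. On a thin set we have $|\rho|=O(1+\log\mu)$.

Recall that $g$ is {\em nondegenerate} if, for each face of $\cP$ including $\cP$ itself, the part of $g$ supported on that face is nonzero and has no singular zero in $(\C^\times)^{n-1}$.

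\begin{lemma}\label{lem:trop}
Let $C\in U_\epsilon$.
\begin{enumerate}
\item[(a)] For every $\rho$, the set $S(\rho)$ is a cone of $\Sigma$.
\item[(b)] The set of $\rho$ for which $S(\rho)$ is interior is closed and thin.
\item[(c)] The set $B_\sigma$ is thin, and $S(\rho)\subset\sigma$ on it.
\item[(d)] The polynomial $g$ is nondegenerate.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Put $S=S(\rho)$ and choose $\sigma$ containing $\sum_{a\in S}\bb_a$. The coordinates of this vector in $\sigma$ are nonnegative and add up to $|S|$. By \eqref{eq:wa},
\begin{equation}\label{eq:prod}
(\eta\mu)^{|S|}\leq\prod_{a\in S}|w_a|\leq\mu^{|S|}\prod_{a\in S}|y_{\sigma,a}|.
\end{equation}
If $\epsilon<\eta^{m'}$, this forces $S\subset\sigma$.

(b) The set is closed because $S(\rho')\subset S(\rho)$ for $\rho'$ near $\rho$. If $S$ is interior, then $\sum_{i\in S}\bb_i=\sum_{j<m}\alpha_j\bb_j$ with every $\alpha_j>0$ and $\sum_j\alpha_j=|S|$. Hence $\sum_j\alpha_j\log|w_j|=|S|\log\mu+O(1)$. Since $|w_j|\leq\mu$, we get $\log|w_j|=\log\mu+O(1)$ for every $j<m$, which is thinness.

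(c) On $B_\sigma$, formula \eqref{eq:wa} gives $|w_a|\leq\epsilon\eta^{-c}\mu_\sigma$ for $a\notin\sigma$, where $c$ depends only on $\Sigma$. For small $\epsilon$ we get $\sum_{a\notin\sigma}|w_a|<\eta\mu_\sigma$. Both claims follow.

(d) The coefficients at the vertices of $\cP$ are nonzero. A singular zero on a face $F$ gives a point $\xi$ with $\sum_{\bb_a\in F}w_a\bb_a=0$. Choose $p\in M_\R$ which equals $1$ on $F$ and is less than $1$ on the rest of $\cP$, and translate $\xi$ by a large multiple of $p$. The identity persists, $\mu$ becomes large, and the monomials outside $F$ become negligible. At the resulting point,
\begin{equation}\label{eq:deg}
\Big\|\sum_{a\in S}w_a\bb_a\Big\|\leq c\,\eta\mu,\qquad\sum_{a\in S}|w_a|\geq\mu/4,
\end{equation}
where $c$ depends only on $\cP$. For small $\eta$ this contradicts the linear independence given by (a).
\end{proof}

Call $\xi$ {\em positive} if $w_a$ is a positive real number for every $a\in S'(\rho)$. At a positive point,
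\begin{equation}\label{eq:pos}
\Re W\geq\sum_{a\in S'(\rho)}|w_a|-\sum_{a\notin S'(\rho)}|w_a|\geq\mu-1-4m'\eta\mu\geq\frac\mu2-1.
\end{equation}

\subsection{Sections and tame cycles}
By a {\em graph} we mean $\{\rho+\ii\theta(\rho)\}\subset M_\C$, oriented by $M_\R$, where $\theta:M_\R\to M_\R$ is smooth and bounded with bounded derivative. We regard integral combinations of graphs as currents, so pieces which coincide with opposite signs cancel. Homology may likewise be computed with integral currents.

A {\em tame cycle} is an integral combination of graphs whose support consists of positive points and lies over a thin set. A {\em tame homotopy} moves each of the graphs linearly, in such a way that the support of the chain swept out has the same two properties.

\begin{construction}\label{constr}
Fix a smooth function $\varphi$ which is $0$ on $(-\infty,\eta]$, is $1$ on $[2\eta,\infty)$, and has $\varphi'>0$ in between. The functions
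$$\varphi_I(\rho)=\prod_{a\in I}\varphi(|w_a|/\mu)\prod_{a\notin I}\big(1-\varphi(|w_a|/\mu)\big),\qquad I\subset\{0,\ldots,m'-1\},$$
add up to $1$ and have bounded derivatives. If $\varphi_I(\rho)\neq0$, then $S'(\rho)\subset I\subset S(\rho)$, so $I$ is a cone.

For each cone $I$ and each $i\in I$, choose $p_{I,i}\in M_\R$ with $\langle\bb_j,p_{I,i}\rangle=\delta_{ij}$ for all $j\in I$. Put
$$\vartheta_i=\sum_{I\ni i}\varphi_I\,p_{I,i},\qquad\theta_k=\sum_i(2\pi k_i-\Im\ell_i)\,\vartheta_i\quad(k\in\Z^m).$$
Let $\Lambda_k$ be the graph of $\theta_k$, and let $\Lambda_k^-=\Lambda_k-\pi\ii\unu$. For $E=\sum_kf_kL^k$ in $K^\T(\bX)$, put $\Lambda(E)=\sum_kf_k\Lambda_k$.
\end{construction}

The maps $\vartheta_i$ have two properties. First, $\vartheta_i$ vanishes near $\rho$ if $i\notin S(\rho)$. Second, $\langle\bb_j,\vartheta_i(\rho)\rangle=\delta_{ij}$ if $j\in S'(\rho)$. By the second property, $\Im\zeta_j=2\pi k_j$ on $\Lambda_k$ for $j\in S'(\rho)$, so every point of $\Lambda_k$ is positive. Translation by $\pi\ii\unu$ changes the sign of $W$, so
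\begin{equation}\label{eq:neg}
\Re W\leq1-\mu/2\quad\text{on }\Lambda_k^-.
\end{equation}

\begin{lemma}\label{lem:tame}
The current $\Lambda(E)$ depends only on the class $E$. If $E\in K_c^\T(\bX)$, then $\Lambda(E)$ is a tame cycle, and $\Lambda(e^pE)$ is tamely homotopic to $\Lambda(E)+2\pi\ii p$ for each $p\in M$.
\end{lemma}

\begin{proof}
Near $\rho$, the map $\theta_k$ depends only on the $k_i$ with $i\in S(\rho)$. So over a neighborhood of $\rho$, the current $\Lambda(E)$ depends only on $E|_{S(\rho)}$, and it is zero if $E|_{S(\rho)}=0$. Lemma \ref{lem:trop}(b) now gives tameness.

For the last claim, shear $\Lambda(E)$ in the $\theta$-direction by
$$2\pi\Big((1-s)\sum_i\langle\bb_i,p\rangle\vartheta_i(\rho)+sp\Big),\qquad0\leq s\leq1.$$
These shears preserve $\rho$, and they preserve $w_j$ for $j\in S'(\rho)$. The result is $\Lambda(e^pE)$ at $s=0$ and $\Lambda(E)+2\pi\ii p$ at $s=1$.
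\end{proof}

\subsection{Compact cycles}
Let $\check T=(\C^\times)^{n-1}$ and $Y=\{g=0\}\subset\check T$, and put $\cX^+=\{\Re u>1\}\subset\cX$.

\begin{lemma}\label{lem:top}
If $g$ is nondegenerate, then $H_n(\cX;\Z)$ is free of rank $\Vol(\cP)$, and $H_n(\cX;\Z)\to H_n(\cX,\cX^+;\Z)$ is an isomorphism.
\end{lemma}

\begin{proof}
The group is free because $\cX$ is smooth and affine of dimension $n$ \cite{AF}. The divisor $\{u=0\}=Y\times\C$ has complement $\check T\times\C^\times$. Since $Y$ is affine of dimension $n-2$, the Gysin sequence gives an exact sequence
\begin{equation}\label{eq:Gysin}
0\to H_{n-1}(\check T)\to H_n(\cX)\to H_{n-2}(Y)\to H_{n-2}(\check T),
\end{equation}
whose last map is induced by the inclusion. So $H_n(\cX)$ has the same rank as $H_{n-1}(\check T,Y)$. By the Lefschetz theorem for nondegenerate hypersurfaces, $H_j(\check T,Y;\Q)=0$ for $j\neq n-1$, and the Euler number of $Y$ is $(-1)^n\Vol(\cP)$; see \cite{DKh}. This gives the rank.

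The set $\cX^+$ is the product of $\check T$ and a half-plane. Hence $H_n(\cX^+)=0$, and the projection $\cX\to\check T$ shows that $H_{n-1}(\cX^+)\to H_{n-1}(\cX)$ is injective. The last claim follows.
\end{proof}

The pairs $(\check T,Y)$ form a topologically locally trivial family over the nondegenerate locus. By \eqref{eq:Gysin}, the groups $H_n(\cX;\Z)$ form a local system there.

By \eqref{eq:pos}, the image of a tame cycle in $\cX$ lies in $\cX^+$ outside a compact set. It therefore defines a class in $H_n(\cX,\cX^+;\Z)$.

\begin{defn}
For $E\in K_c^\T(\bX)$, let $\gamma(E)\in H_n(\cX;\Z)$ be the class corresponding to $\Lambda(E)$ under the isomorphism of Lemma \ref{lem:top}.
\end{defn}

Concretely, let $\Lambda^R$ be the part of $\Lambda(E)$ over the ball $|\rho|\leq R$, for $R$ large. Its boundary bounds a chain $B^R$ in $\cX^+$, and $\Lambda^R-B^R$ represents $\gamma(E)$.

The image of $\Lambda_k^-$ is a {\em closed} submanifold of $\cX$. Indeed, it is closed in $\{v\neq0\}$. If $v\to0$ on it while $z$ stays in a compact set, then $\mu\to\infty$, so $|u|\to\infty$ by \eqref{eq:neg}. Thus intersection with $\Lambda_k^-$ is a homomorphism $H_n(\cX;\Z)\to\Z$. As $\Lambda_k^-$ misses $\cX^+$, we have $\Lambda_k^-\cdot\gamma(E)=\Lambda_k^-\cdot\Lambda(E)$.

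\begin{lemma}\label{lem:osc}
We have $\int_{\gamma(E)}\cOm=\int_{\Lambda(E)}e^{-W}d\xi$.
\end{lemma}

\begin{proof}
The $\C^\times$-action $(u,v)\mapsto(su,s^{-1}v)$ preserves $\cOm$ and is trivial on homology. So $\int_{\gamma(E)}e^{-su}\cOm$ does not depend on $s\in\C^\times$. Letting $s\to0$ gives $\int_{\gamma(E)}\cOm=\int_{\gamma(E)}e^{-u}\cOm$.

On $\cX^+$ we have $e^{-u}\cOm=d\omega$, where
$$\omega=\pm\Big(\int_u^{u+\infty}e^{-s}\frac{ds}s\Big)\frac{dz_1}{z_1}\wedge\cdots\wedge\frac{dz_{n-1}}{z_{n-1}}.$$
Hence the period equals $\int_{\Lambda^R}e^{-W}d\xi-\int_{\partial\Lambda^R}\omega$. The coefficient of $\omega$ is at most $e^{-\Re u}$ in absolute value, and $\partial\Lambda^R$ has volume $O(R^{n-1})$. By thinness and \eqref{eq:pos}, the second integral tends to $0$ as $R\to\infty$.
\end{proof}

\section{Computation of intersection numbers and periods}\label{sec:computation}

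In this section we compute two invariants of $\Lambda(E)$ in the universal cover $M_\C$. For $E\in K_c^\T(\bX)$, put
$$\iota_{k'}(E)=\sum_{p\in M}\big((\Lambda_{k'}^-+2\pi\ii p)\cdot\Lambda(E)\big)\,e^p\in\Z[M],\qquad\Pi_\lambda(E)=\int_{\Lambda(E)}e^{-W+\langle\lambda,\xi\rangle}d\xi .$$
By \eqref{eq:pos} and \eqref{eq:neg}, the intersections take place where $\mu\leq2$, which is a compact part of a tame cycle. Only finitely many $p$ contribute, because the graphs are bounded in $\theta$. The integral converges rapidly and is entire in $\lambda$.

Both quantities are invariant under tame homotopies, the second by Stokes' theorem. By Lemma \ref{lem:tame}, both are $\Z[M]$-linear in $E$. So by Proposition \ref{prop:K}(c), it suffices to compute them for $E=L^k\cO_\sigma$.

\subsection{The local model}
Fix $\sigma$ and $k$. For $I\subset\sigma$, let $\Lambda^{\mathrm{loc}}_I$ be the graph given by
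$$\Im\zeta_i=2\pi k_i-2\pi\varphi(|w_i|/\mu_\sigma)\quad(i\in I),\qquad\Im\zeta_i=2\pi k_i\quad(i\in\sigma\setminus I).$$

\begin{lemma}\label{lem:local}
The cycle $\Lambda(L^k\cO_\sigma)$ is tamely homotopic to $\Lambda^{\mathrm{loc}}=\sum_{I\subset\sigma}(-1)^{|I|}\Lambda_I^{\mathrm{loc}}$, and the support of $\Lambda^{\mathrm{loc}}$ lies over $B_\sigma$.
\end{lemma}

\begin{proof}
The cycle $\Lambda(L^k\cO_\sigma)$ is the alternating sum of the graphs of $\theta_k-2\pi\sum_{i\in I}\vartheta_i$. Move the $I$-th graph linearly to $\Lambda_I^{\mathrm{loc}}$.

If $\rho\notin B_\sigma$, then $|w_i|<\eta\mu_\sigma\leq\eta\mu$ for some $i\in\sigma$. Both $\vartheta_i$ and $\varphi(|w_i|/\mu_\sigma)$ vanish near $\rho$. So for $I\not\ni i$, the terms $I$ and $I\cup\{i\}$ cancel there throughout the homotopy. Hence everything is supported over the thin set $B_\sigma$.

If $\rho\in B_\sigma$ and $j\in S'(\rho)$, then $j\in\sigma$ and $|w_j|\geq2\eta\mu_\sigma$. At both ends of the homotopy, $\Im\zeta_j$ equals $2\pi(k_j-1)$ if $j\in I$, and $2\pi k_j$ otherwise. So all points over $B_\sigma$ remain positive.
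\end{proof}

\subsection{Intersection numbers}
\begin{prop}\label{prop:int}
We have $\iota_{k'}(E)=(-1)^{n(n-1)/2}\chi^\T(L^{k'},E)$. Consequently, in $\cX$,
\begin{equation}\label{eq:int}
\Lambda_{k'}^-\cdot\gamma(E)=(-1)^{n(n-1)/2}\chi(L^{k'},E).
\end{equation}
\end{prop}

\begin{proof}
Let $E=L^k\cO_\sigma$, and replace $\Lambda(E)$ by $\Lambda^{\mathrm{loc}}$. Move $\Lambda_{k'}^-+2\pi\ii p$ linearly to the plane
$$\Im\zeta_i=2\pi(k'_i+\langle\bb_i,p\rangle)-\pi\qquad(i\in\sigma).$$
Over $B_\sigma$, the monomials indexed by $S'(\rho)$ stay negative, so \eqref{eq:neg} holds throughout. The intersection number with $\Lambda^{\mathrm{loc}}$ is therefore unchanged.

The plane meets $\Lambda_I^{\mathrm{loc}}$ only if $I=\sigma$ and $k_i-k'_i=\langle\bb_i,p\rangle$ for all $i\in\sigma$. In that case it meets it where $\varphi(|w_i|/\mu_\sigma)=1/2$ for all $i\in\sigma$. The map $\Re\zeta\mapsto(|w_i|/\mu_\sigma)_{i\in\sigma}$ is the gradient of the strictly convex function $\log\mu_\sigma$. It is an orientation-preserving diffeomorphism onto the open standard simplex. So there is exactly one intersection point, and it is transverse.

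At a transverse point, the graphs of $\theta'$ and $\theta$ meet with sign $(-1)^{n(n-1)/2}\operatorname{sgn}\det(d\theta-d\theta')$. Here the determinant has sign $(-1)^n$, which cancels the coefficient $(-1)^{|\sigma|}$. On the other side, $\chi^\T(L^{k'},L^k\cO_\sigma)$ equals $e^p$ if $k_i-k_i'=\langle\bb_i,p\rangle$ for all $i\in\sigma$, and it is $0$ if there is no such $p$. This proves the first formula. Setting every $e^p=1$ gives \eqref{eq:int}.
\end{proof}

\subsection{Periods}
\begin{prop}\label{prop:equiv}
For $\lambda$ near $0$,
$$\Pi_\lambda(E)=(2\pi\ii)^ne^{-\pi\ii\langle\lambda,\unu\rangle}\sum_\sigma\sum_{\nu\in\Bx(\sigma)}E_{\sigma,\nu}(\lambda)\,\Phi_\nu(-\lambda^\sigma).$$
\end{prop}

\begin{proof}
Both sides are $\Z[M]$-linear, so we may take $E=L^k\cO_\sigma$. First we show that, for all $s\in\C^\sigma$,
\begin{equation}\label{eq:Hankel}
\int_{\Lambda^{\mathrm{loc}}}e^{\sum_{i\in\sigma}(s_i\zeta_i-w_i)}d\xi
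=\frac1{|G_\sigma|}\prod_{i\in\sigma}e^{2\pi\ii k_is_i}(1-e^{-2\pi\ii s_i})\Gamma(s_i)
=\frac1{|G_\sigma|}\prod_{i\in\sigma}\frac{2\pi\ii\,e^{2\pi\ii k_is_i-\pi\ii s_i}}{\Gamma(1-s_i)}.
\end{equation}
The second equality is the reflection formula. Both ends are entire in $s$, so we may assume that every $\Re s_i>0$.

Move $\Lambda_I^{\mathrm{loc}}$ linearly to the plane on which $\Im\zeta_i$ is $2\pi(k_i-1)$ for $i\in I$ and $2\pi k_i$ for $i\notin I$. Throughout this homotopy, $w_i>0$ whenever $|w_i|\geq2\eta\mu_\sigma$. As in \eqref{eq:pos}, we get $\Re\sum_{i\in\sigma}w_i\geq\mu_\sigma/2-1$ everywhere. The integrand thus decays exponentially on each graph separately, and Stokes' theorem applies. The integral over the plane is a product of Euler integrals, and the change of variables from $\xi$ to $\zeta$ contributes $1/|G_\sigma|$. Summing over $I$ gives \eqref{eq:Hankel}.

Now expand $\exp(-\sum_{a\notin\sigma}w_a)$ as a power series in the integral defining $\Pi_\lambda(E)$. On the support of $\Lambda^{\mathrm{loc}}$ we have $S'(\rho)\subset\sigma$, so \eqref{eq:pos} gives
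$$\Re\sum_{i\in\sigma}w_i-\sum_{a\notin\sigma}|w_a|\geq\frac\mu2-1.$$
We may therefore integrate term by term. The exponents $(d_a)_{a\notin\sigma}$ of a term determine a relation $d\in\K_\sigma$. That term is
$$\prod_{a\notin\sigma}\frac{(-C_a)^{d_a}}{d_a!}\prod_{i\in\sigma}e^{-\ell_is_i}$$
times \eqref{eq:Hankel}, with $s_i=\lambda_i^\sigma-d_i$. Since $\sum_is_i=\langle\lambda,\unu\rangle+\sum_{a\notin\sigma}d_a$, the signs $(-1)^{d_a}$ cancel, and
$$\Pi_\lambda(E)=\frac{(2\pi\ii)^ne^{-\pi\ii\langle\lambda,\unu\rangle}}{|G_\sigma|}\sum_{d\in\K_\sigma}e^{2\pi\ii\sum_{i\in\sigma}k_i(c_{\nu(d)i}+\lambda_i^\sigma)}\prod_a\frac{C_a^{d_a-\lambda_a^\sigma}}{\Gamma(1+d_a-\lambda_a^\sigma)}.$$
Finally, let $\nu\in\Bx(\sigma)$, and let $d\in\K\setminus\K_\sigma$ satisfy $\nu(d)=\nu$. Then $d_a$ is a negative integer for some $a\notin\sigma$, so $d$ contributes nothing to $\Phi_\nu(-\lambda^\sigma)$. The formula follows.
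\end{proof}

\begin{prop}\label{prop:period}
With $(t,\tau)$ given by \eqref{eq:mirrormap},
$$\frac1{(2\pi\ii)^n}\int_{\gamma(E)}\cOm=\chi(\cH,E)=Z_{t,\tau}(E).$$
\end{prop}

\begin{proof}
By Lemma \ref{lem:osc}, the period is $\Pi_0(E)$. Let $\lambda\to0$ along a generic line in Proposition \ref{prop:equiv}. Along this line, each $E_{\sigma,\nu}$ has a pole of order at most $n$.

Choose a Laurent polynomial $f$ such that $f(e^{2\pi\ii(x-c_\nu)})$ agrees with $\Phi_\nu(x)$ to high order at $x=0$, for every $\nu$. Then $f(L)=\cH$ in $K(\bX)_\C$. By \eqref{eq:Lef}, the double sum in Proposition \ref{prop:equiv} differs from $\chi^\T(f(L^{-1})E)$ by a quantity which tends to $0$. This gives the first equality.

For the second, substitute Theorem \ref{thm:closed} into Definition \ref{defn:Z} and apply Atiyah-Bott localization on each $\bX_\nu$. The class $D_i$ restricts to $\lambda_i^\sigma$ at $V(\sigma)$. The tangent weights of $\bX_\nu$ there are the $\lambda_i^\sigma$ with $i\in\sigma$ and $c_{\nu i}=0$. Put $s_i=c_{\nu i}+\lambda_i^\sigma$. The contribution of $(\sigma,\nu)$ to $(2\pi\ii)^nZ_{t,\tau}(E)$ is
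$$(-1)^{\age(\nu)}\,\Phi_\nu(-\lambda^\sigma)\,\frac{E|_\sigma(e^{2\pi\ii s})}{|G_\sigma|}\prod_{i\in\sigma}\Gamma(s_i)\Gamma(1-s_i).$$
We have $\Gamma(s_i)\Gamma(1-s_i)=2\pi\ii\,e^{-\pi\ii s_i}/(1-e^{-2\pi\ii s_i})$ and $\sum_is_i=\age(\nu)+\langle\lambda,\unu\rangle$. So this contribution is exactly the $(\sigma,\nu)$ term of Proposition \ref{prop:equiv}.
\end{proof}

\section{Open mirror theorems}\label{sec:theorems}

In this section we prove the two main theorems and give some examples.

\subsection{Proof of Theorem \ref{thm:main}}
By Theorem \ref{thm:disk}, it suffices to work with an arbitrary $C\in U_\epsilon$. Put $V=\Vol(\cP)$. By Proposition \ref{prop:K}, we can choose a basis $F_1,\ldots,F_V$ of $K(\bX)$ and classes $E_1,\ldots,E_V\in K_c^\T(\bX)$ whose images form the dual basis of $K_c(\bX)$.

Write each $F_s$ as a combination of the $L^k$, and intersect with the same combination of the $\Lambda_k^-$. This defines a homomorphism $H_n(\cX;\Z)\to\Z^V$. By \eqref{eq:int}, it takes the $\gamma(E_s)$ to the standard basis, up to sign, so it is onto. By Lemma \ref{lem:top}, its source is free of rank $V$, so it is an isomorphism.

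It follows that the $\gamma(E_s)$ form a basis of $H_n(\cX;\Z)$. It also follows that $\gamma(E)$ is determined by the integers $\chi(F_s,E)$. Hence $\gamma$ descends to an isomorphism $K_c(\bX)\to H_n(\cX;\Z)$, which is characterized by \eqref{eq:int}.

The submanifolds $\Lambda_k^-$ vary in a proper family with $C$, so $\gamma$ is flat. Changing the choices in Construction \ref{constr}, or shrinking $\eta$, changes $\Lambda_k$ by a linear homotopy along which \eqref{eq:pos} holds. So $\gamma$ does not depend on these choices.

Property (1) is Proposition \ref{prop:period}. Property (3) holds because the substitution $\ell_i\mapsto\ell_i+2\pi\ii$ has the same effect on $\theta_k$ as $k_i\mapsto k_i-1$.

For (2), lift $F$ to $\sum_kf_kL^k$ in $K_c^\T(\bX)$. Apply $(u,v)\mapsto(-u,-v)$, which is isotopic to the identity, to the representative $\Lambda^R-B^R$ of $\gamma(F)$. The result agrees with $\sum_kf_k\Lambda_k^-$ outside $\{\Re u<-1\}$. By \eqref{eq:pos}, the representative of $\gamma(E)$ lies in $\{\Re u\geq-1/2\}$. So $\gamma(F)\cdot\gamma(E)=\sum_kf_k\,\Lambda_k^-\cdot\gamma(E)$, and \eqref{eq:int} gives (2).
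\qed

\subsection{Proof of Theorem \ref{thm:open}}\label{sec:open}
Let $\Bbbk\subset\C$ be a subring. By Theorem \ref{thm:main} and Propositions \ref{prop:K}(b) and \ref{prop:period}, the flat classes in $H_n(\cX;\Bbbk)$ correspond bijectively to the additive maps $\psi:K(\bX)\to\Bbbk$. The class corresponding to $\psi$ has period $(2\pi\ii)^n\psi(\cH)$.

(1) Take $\psi_0=\ev_0$ and $\psi_s=-\langle c_1(\cdot),d^{(s)}\rangle$. These are integer-valued, since $\psi_s(L^k)=-k\cdot d^{(s)}$. Their periods are as claimed, by \eqref{eq:H}. The lattice of relations is saturated in $\Z^m$, so the map $(\psi_0,\ldots,\psi_r):K(\bX)\to\Z^{r+1}$ is onto. Hence the $\psi_s$ are part of a basis of the dual lattice.

(2) The map $\ev_\nu$ takes values in $\Z[\varpi]$, and \eqref{eq:H} gives its period. This defines $\gamma_\nu$.

Conversely, suppose that $\psi$ takes values in a field $\Bbbk$ and that $\psi(\cH)=\kappa\tau_\nu$ with $\kappa\neq0$. The substitution $\ell_i\mapsto\ell_i+2\pi\ii$ multiplies $\cH$ by $L_i$ and multiplies $\tau_\nu$ by $\ev_\nu(L_i)$. Therefore
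$$\psi(f\cH)=\kappa\,\ev_\nu(f)\,\tau_\nu\qquad\text{for all }f\in K(\bX)_\C.$$
Taking $f\in K_\nu$ shows that $\psi|_{K_\nu}\neq0$. Taking $f\in K_{\nu'}$ with $\nu'\neq\nu$ shows that $\psi$ vanishes on $K_{\nu'}\cH$. If the function $\Phi_{\nu'}(0)$ of $C$ is not identically zero, then for generic $C$ the component of $\cH$ in $K_{\nu'}$ is a unit, and so $\psi|_{K_{\nu'}}=0$.

Now suppose $\varpi\notin\Bbbk$. Then some automorphism of $\C$ over $\Bbbk$ takes $\varpi$ to $\varpi^j$, where $1<j<o(\nu)$ and $j$ is prime to $o(\nu)$. This automorphism commutes with $\psi$. It carries $K_\nu$ to $K_{\nu'}$, where $\nu'=\sum_i\{jc_{\nu i}\}\bb_i\neq\nu$. So $\psi|_{K_{\nu'}}\neq0$.

Consider the relation $d\in\K$ with $d_\nu=j$, with $d_i=-jc_{\nu i}$, and with all other entries zero. It has $\nu(d)=\nu'$, and none of its entries is a negative integer. So $C^d$ has a nonzero coefficient in $\Phi_{\nu'}(0)$, and $\psi|_{K_{\nu'}}=0$. This is a contradiction.
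\qed

\subsection{Examples}
\noindent(1) $\bX=[\C^2/\Z_2]$. The SYZ mirror is given by $g=1+2\sin(\tau/2)z+z^2$, with roots $e^{\pm\ii(\pi+\tau)/2}$. By \eqref{eq:H}, the two simple sheaves at the origin have central charges $\frac12\pm\frac\tau{2\pi}$. These are the periods, divided by $(2\pi\ii)^2$, of the two spheres lying over the arcs of the unit circle between the roots.

\smallskip
\noindent(2) $\bX=[\C^3/\Z_3]$. The parameter $\tau$ has order $3$. So $(2\pi\ii)^3\tau/\Gamma(2/3)^3$ is a period over $\Z[e^{2\pi\ii/3}]$, while no nonzero multiple of $\tau$ is the period of a real cycle.

\smallskip
\noindent(3) $\bX=[\C^4/\{\pm1\}]$. There are no sectors of age one. The group $H_4(\cX;\Z)$ has a basis of two cycles, each with period $(2\pi\ii)^4/2$, and their intersection matrix is $\left(\begin{smallmatrix}8&-8\\-8&8\end{smallmatrix}\right)$. Thus in dimension four the periods of $\cOm$ need not separate cycles, and the lattice cannot be recovered from them alone.

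\section{Application to crepant transformations}\label{sec:wall}

In this section we follow the lattice $H_n(\cX;\Z)$ from one large volume limit to another. A regular triangulation $\Sigma$ of $\cP$ has a chamber in the secondary fan \cite[Chapter 7]{GKZ}. It consists of the $h\in\R^{m'}$ with $h\cdot d^{\sigma,a}>0$ for all maximal cones $\sigma$ of $\Sigma$ and all $a\notin\sigma$.

Let $\Sigma_\pm$ be triangulations whose chambers share a facet, and let $\bX_\pm$ be the corresponding orbifolds. The facet spans the hyperplane orthogonal to a primitive integral relation $d^0$. We choose its sign so that $d^0$ is positive on the chamber of $\Sigma_+$, and we put $\varkappa=\sum_{d_a^0>0}d_a^0$. On $\bX_\pm$ we set $L_a=1$ if $\bb_a$ is not a ray, so that $L^k$ makes sense for all $k\in\Z^{m'}$.

The set $\{a\mid\pm d_a^0>0\}$ lies in no maximal cone $\sigma$ of $\Sigma_\pm$. Otherwise $\pm d^0=\sum_{a\notin\sigma}\pm d_a^0\,d^{\sigma,a}$ would be nonpositive on the chamber of $\Sigma_\pm$. Hence $\prod_{\pm d_a^0>0}(1-L_a)=0$ in $K(\bX_\pm)$. This relation shows that both $K$-groups are spanned by the line bundles $L^k$ in the {\em window}
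\begin{equation}\label{eq:window}
0\leq k\cdot d^0<\varkappa .
\end{equation}

\begin{thm}[Integral open crepant transformation theorem]\label{thm:wall}
There is an isomorphism $\W:K(\bX_+)\to K(\bX_-)$ with $\W(L^k)=L^k$ for all $k$ satisfying \eqref{eq:window}, and there is a path of nondegenerate polynomials from $U_\epsilon^+$ to $U_\epsilon^-$, such that the following hold.
\begin{enumerate}
\item Parallel transport along the path takes $\gamma_+(E)$ to $\gamma_-(E')$, where $E'$ is determined by $\chi(\W F,E')=\chi(F,E)$ for all $F\in K(\bX_+)$.
\item The class $\W\cH_+$ continues analytically to $\cH_-$. In particular, the flat coordinates of $\bX_-$ are the continuations of
$$\sum_it_i^-D_i=2\pi\ii\,c_1(\W\cH_+),\qquad\tau_\nu^-=\ev_\nu(\W\cH_+)\prod_i\Gamma(1-c_{\nu i}).$$
\end{enumerate}
\end{thm}

The condition \eqref{eq:window} is the grade restriction rule of Herbst-Hori-Page \cite{HHP}. Up to tensoring with line bundles, $\W$ is induced by the Fourier-Mukai equivalence of the wall \cite{CIJS}.

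\begin{proof}
Choose a point $h$ in the interior of the facet which is orthogonal to no relation other than the multiples of $d^0$. For a maximal cone $\sigma$ of $\Sigma_\pm$ we have $h\cdot d^{\sigma,a}\geq0$, with equality only if $d^{\sigma,a}$ is a positive multiple of $\pm d^0$. For $\sigma$ in $\Sigma_+$, put $\bar\sigma=\sigma\cup\{a\notin\sigma\mid h\cdot d^{\sigma,a}=0\}$. Every relation supported on $\bar\sigma$ is a multiple of $d^0$.

Choose $\alpha\in\R^{m'}$ with $\alpha\cdot d^0=\pi(\varkappa-1)$, and consider the path
$$\log C(s)=-Th-sd^0+\ii\alpha,\qquad -s_0\leq s\leq s_0.$$
Take $\eta\leq1/(8m'\varkappa)$ small, then $s_0$ large, and then $T$ large. Then $C(\pm s_0)\in U_\epsilon^\pm$. Along the path, all $|y_{\sigma,a}|$ are bounded independently of $T$, and those with $a\notin\bar\sigma$ tend to $0$ as $T\to\infty$. By \eqref{eq:prod}, every $S(\rho)$ is therefore contained in some $\bar\sigma$.

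We first check nondegeneracy. If it failed, we would obtain a point satisfying \eqref{eq:deg}, with $S\subset\bar\sigma$. Then $(w_a)_{a\in\bar\sigma}$ would lie within $O(\eta\mu)$ of a complex multiple of $d^0$ whose size is comparable to $\mu$. Taking arguments in $\prod_aw_a^{d_a^0}=\prod_aC_a^{d_a^0}$ gives $\alpha\cdot d^0\equiv\pi\varkappa+O(\eta)$ modulo $2\pi$. This contradicts the choice of $\alpha$.

Now let $k$ satisfy \eqref{eq:window}, and put
$$\alpha'_a=\operatorname{sgn}(d_a^0)\,\frac{(\alpha-2\pi k)\cdot d^0}{2\varkappa}.$$
Then $(2\pi k+\alpha'-\alpha)\cdot d^0=0$. The window condition gives $|\alpha_a'|\leq\frac\pi2-\frac\pi{2\varkappa}$, so $\cos\alpha_a'\geq1/\varkappa$. For each subset $I$ of some $\bar\sigma$, we can therefore choose $\theta^I\in M_\R$ with
$$\alpha_a+\langle\bb_a,\theta^I\rangle=2\pi k_a+\alpha'_a\qquad(a\in I).$$
On the graph of $\sum_I\varphi_I\theta^I$, each $w_a$ with $a\in S'(\rho)$ has argument $2\pi k_a+\alpha_a'$. As in \eqref{eq:pos}, this gives
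$$\Re W\geq\frac{\mu-1}\varkappa-4m'\eta\mu\geq\frac\mu{2\varkappa}-1.$$
At $s=\pm s_0$, the same estimate holds along the linear homotopy from this graph to the section $\Lambda_k$ of $\bX_\pm$.

After translation by $-\pi\ii\unu$, we obtain a proper family of closed submanifolds of the mirrors, which joins the $\Lambda_k^-$ of $\bX_+$ to the $\Lambda_k^-$ of $\bX_-$. Its intersection number with a flat class is constant. So if $\gamma_+(E)$ is transported to $\gamma_-(E')$, then \eqref{eq:int} gives
$$\chi_{\bX_+}(L^k,E)=\chi_{\bX_-}(L^k,E')\qquad\text{for all $k$ in the window.}$$
By Theorem \ref{thm:main}, the map $E\mapsto E'$ is an isomorphism. Let $\W$ be the inverse of its adjoint for the perfect pairings $\chi$. The last identity says that $\W(L^k)=L^k$ on the window, which proves (1).

Periods continue analytically under parallel transport. So by Proposition \ref{prop:period}, the function $\chi(\W\cH_+,E')=\chi(\cH_+,E)$ continues to $\chi(\cH_-,E')$ for every $E'$. Together with \eqref{eq:H}, this proves (2).
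\end{proof}

\begin{thebibliography}{99}

\bibitem{Abouzaid}
M.~Abouzaid, \emph{Morse homology, tropical geometry, and homological mirror symmetry for toric varieties}, Selecta Math. (N.S.) \textbf{15} (2009), 189--270.

\bibitem{AF}
A.~Andreotti and T.~Frankel, \emph{The Lefschetz theorem on hyperplane sections}, Ann. of Math. (2) \textbf{69} (1959), 713--717.

\bibitem{BCS}
L.~Borisov, L.~Chen, and G.~Smith, \emph{The orbifold Chow ring of toric Deligne-Mumford stacks}, J. Amer. Math. Soc. \textbf{18} (2005), 193--215.

\bibitem{BH06}
L.~Borisov and R.~P. Horja, \emph{Mellin-Barnes integrals as Fourier-Mukai transforms}, Adv. Math. \textbf{207} (2006), 876--927.

\bibitem{BH15}
L.~Borisov and R.~P. Horja, \emph{Applications of homological mirror symmetry to hypergeometric systems: duality conjectures}, Adv. Math. \textbf{271} (2015), 153--187.

\bibitem{CCLT}
K.~Chan, C.-H. Cho, S.-C. Lau, and H.-H. Tseng, \emph{Gross fibrations, SYZ mirror symmetry, and open Gromov-Witten invariants for toric Calabi-Yau orbifolds}, J. Differential Geom. \textbf{103} (2016), 207--288; arXiv:1306.0437.

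\bibitem{CLL}
K.~Chan, S.-C. Lau, and N.~C. Leung, \emph{SYZ mirror symmetry for toric Calabi-Yau manifolds}, J. Differential Geom. \textbf{90} (2012), 177--250.

\bibitem{CLT}
K.~Chan, S.-C. Lau, and H.-H. Tseng, \emph{Enumerative meaning of mirror maps for toric Calabi-Yau manifolds}, Adv. Math. \textbf{244} (2013), 605--625.

\bibitem{CCIT}
T.~Coates, A.~Corti, H.~Iritani, and H.-H. Tseng, \emph{A mirror theorem for toric stacks}, Compos. Math. \textbf{151} (2015), 1878--1912.

\bibitem{CIJ}
T.~Coates, H.~Iritani, and Y.~Jiang, \emph{The crepant transformation conjecture for toric complete intersections}, Adv. Math. \textbf{329} (2018), 1002--1087.

\bibitem{CIJS}
T.~Coates, H.~Iritani, Y.~Jiang, and E.~Segal, \emph{$K$-theoretic and categorical properties of toric Deligne-Mumford stacks}, Pure Appl. Math. Q. \textbf{11} (2015), 239--266.

\bibitem{DKh}
V.~Danilov and A.~Khovanskii, \emph{Newton polyhedra and an algorithm for computing Hodge-Deligne numbers}, Math. USSR-Izv. \textbf{29} (1987), 279--298.

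\bibitem{DK}
C.~Doran and M.~Kerr, \emph{Algebraic $K$-theory of toric hypersurfaces}, Commun. Number Theory Phys. \textbf{5} (2011), 397--600.

\bibitem{Fang}
B.~Fang, \emph{Central charges of T-dual branes for toric varieties}, arXiv:1611.05153.

\bibitem{FLYZ}
B.~Fang, C.-C.~M. Liu, S.~Yu, and Z.~Zong, \emph{Remodeling conjecture with descendants}, arXiv:2504.15696.

\bibitem{GKZ}
I.~M. Gelfand, M.~M. Kapranov, and A.~V. Zelevinsky, \emph{Discriminants, resultants, and multidimensional determinants}, Birkh\"auser, Boston, 1994.

\bibitem{GS}
M.~Gross and B.~Siebert, \emph{From real affine geometry to complex geometry}, Ann. of Math. (2) \textbf{174} (2011), 1301--1428.

\bibitem{Han}
Z.~Han, \emph{Central charges in local mirror symmetry via hypergeometric duality}, arXiv:2404.16258.

\bibitem{Hanlon}
A.~Hanlon, \emph{Monodromy of monomially admissible Fukaya-Seidel categories mirror to toric varieties}, Adv. Math. \textbf{350} (2019), 662--746.

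\bibitem{HHP}
M.~Herbst, K.~Hori, and D.~Page, \emph{Phases of $N=2$ theories in $1+1$ dimensions with boundary}, arXiv:0803.2045.

\bibitem{Hosono}
S.~Hosono, \emph{Central charges, symplectic forms, and hypergeometric series in local mirror symmetry}, Mirror symmetry V, AMS/IP Stud. Adv. Math., vol.~38, Amer. Math. Soc., 2006, pp.~405--439.

\bibitem{Iritani09}
H.~Iritani, \emph{An integral structure in quantum cohomology and mirror symmetry for toric orbifolds}, Adv. Math. \textbf{222} (2009), 1016--1079.

\bibitem{Iritani23}
H.~Iritani, \emph{Mirror symmetric Gamma conjecture for Fano and Calabi-Yau manifolds}, preprint, 2023.

\bibitem{LLW}
S.-C. Lau, N.~C. Leung, and B.~Wu, \emph{Mirror maps equal SYZ maps for toric Calabi-Yau surfaces}, Bull. Lond. Math. Soc. \textbf{44} (2012), 255--270.

\bibitem{MH}
S.-J. Matsubara-Heo, \emph{Euler and Laplace integral representations of GKZ hypergeometric functions}, arXiv:1904.00565.

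\bibitem{RS}
H.~Ruddat and B.~Siebert, \emph{Period integrals from wall structures via tropical cycles, canonical coordinates in mirror symmetry and analyticity of toric degenerations}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{132} (2020), 1--82.

\bibitem{Wang}
J.~Wang, \emph{The Gamma conjecture for tropical curves in local mirror symmetry}, arXiv:2011.01729.

\bibitem{Yamamoto}
Y.~Yamamoto, \emph{Lifts of cycles in tropical hypersurfaces and the Gamma conjecture}, arXiv:2602.08666.

\end{thebibliography}

\end{document}
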